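# Dirac-type theorems hold in random hypergraphs of every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $k\ge3$ and $1\le d<k$, we prove that the minimum $d$-degree thresholds for perfect matchings and for loose Hamilton cycles transfer to the random $k$-uniform hypergraph, with no assumption on the edge probability. For matchings this is a conjecture of Ferber and Kwan, and it contains a local resilience version of the Johansson–Kahn–Vu theorem. The proof uses no absorbers. It rests on a deterministic theorem about sparse pseudorandom hypergraphs, proved by showing that an exact expansion of a weighted count of solutions does not vanish.

## 1. Introduction

Throughout, $k\ge3$, and a $k$-graph is a $k$-uniform hypergraph. Its minimum $d$-degree $\delta_d$ is the least number of edges containing a set of $d$ vertices. A *loose cycle* is a cyclic sequence of edges in which consecutive edges share exactly one vertex and other pairs are disjoint.

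Let $\mu^{\rm pm}_d(k)$ be the least $\mu$ such that, for every $\gamma>0$ and all large $n$ divisible by $k$, every $n$-vertex $k$-graph with $\delta_d\ge(\mu+\gamma)\binom{n-d}{k-d}$ has a perfect matching. Define $\mu^{\rm lc}_d(k)$ likewise for loose Hamilton cycles, with $k-1$ dividing $n$. We write $\mathrm H_k(n,p)$ for the binomial random $k$-graph, and w.h.p. for "with probability tending to one".

**Theorem 1.** *Fix $k\ge3$, $1\le d<k$ and $\gamma>0$, and let $p=p(n)\in(0,1]$ be arbitrary. Then w.h.p. $G\sim\mathrm H_k(n,p)$ has the following properties.*

*(a) If $k\mid n$, every spanning $H\subseteq G$ with $\delta_d(H)\ge(\mu^{\rm pm}_d(k)+\gamma)p\binom{n-d}{k-d}$ has a perfect matching.*

*(b) If $(k-1)\mid n$, every spanning $H\subseteq G$ with $\delta_d(H)\ge(\mu^{\rm lc}_d(k)+\gamma)p\binom{n-d}{k-d}$ has a loose Hamilton cycle.*

The statement has content from $p=\Theta(n^{d-k}\log n)$ upwards; below that, $\delta_d(G)=0$. The constants cannot be lowered, as one sees by intersecting $G$ with a dense extremal example.

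Following the recent proof of Feige's conjecture, it is known that $\mu^{\rm pm}_d(k)=\max\{1/2,\,1-(1-1/k)^{k-d}\}$; see [HLWY]. We do not use the value of either threshold.

### Previous results

The graph analogue for $p\gg\log n/n$ is due to Lee and Sudakov [LS]. The random $k$-graph itself has a perfect matching [JKV] and a loose Hamilton cycle [DFLS] once $p\gg n^{1-k}\log n$.

Part (a) is Conjecture 1.3 of Ferber and Kwan [FK] for $k\ge3$. They singled out $d=1$ and $p\approx n^{1-k}\log n$ as its hardest and most interesting case. Part (b) answers questions raised in [AKLMS] and [PT]. The best previously known ranges were as follows.

| Structure | Range | Source |
|---|---|---|
| matching, $d=k-1$ | $p\ge C\log n/n$ | Ferber–Hirschfeld [FH] |
| matching | $p\ge\max\{n^{-k/2+\gamma},Cn^{2-k}\}$ | Ferber–Kwan [FK] |
| loose cycle, $k=3$ | $p\ge C\max\{n^{-3/2},n^{d-3}\}\log n$ | Petrova–Trujić [PT] |
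| loose cycle | $p\ge\max\{n^{-(k-1)/2+\gamma},Cn^{d-k}\log n\}$ | Alvarado–Kohayakawa–Lang–Mota–Stagni [AKLMS] |

For $d=1$ these results require polynomial vertex degrees, whereas Theorem 1 reaches logarithmic degrees. Optimal probabilities were known in the robustness problem, where a dense Dirac hypergraph is fixed *before* the random edges are exposed [PSSS, KKKOP, KMP, JLS]. In Theorem 1 the subgraph is chosen afterwards.

### Method

Absorbers of bounded size do not exist at these densities. We replace them by Theorem 3, a deterministic blow-up theorem that applies even at large constant degree.

We expand a weighted count of solutions around the complete $k$-partite $k$-graph, in a form in which tree-like terms cancel. Each remaining class of terms is bounded in two ways: by local sparsity, and by operator norms. Neither bound suffices, but a geometric mean of the two does.

The expansion is a signed form of the loop series of Chertkov and Chernyak [CC]. Expanding around a complete structure has precedents in [Go] and [EMM]. The idea that the multilinear part of a polynomial can be extracted at exponential cost appears in [OOS]. The use of small random sets of clusters to handle an unknown threshold follows [FK].

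We use the standard Chernoff, martingale Chernoff and bounded-differences inequalities. Hierarchies $a\ll b$ are chosen from right to left.

## 2. A deterministic theorem

Let $V_1,\dots,V_k$ be disjoint sets of size $N$. In Sections 2 and 3, an *edge* is any $e=(e_1,\dots,e_k)\in V_1\times\dots\times V_k$, also regarded as a set. A *weighting* is a function $a$ on edges, and $\deg_a(v)=\sum_{e\ni v}a_e$. We write $a^F=\prod_{e\in F}a_e$, and similarly for other indexed families.

A *fractional perfect matching* is a nonnegative weighting with all degrees $1$. The constant weighting $\bar w=N^{1-k}$ is one.

Consider the form $\sum_ea_e\prod_if_i(e_i)$.

- The norm $\|a\|_\square$ is its maximum modulus over indicator functions $f_i$.
- The norm $\|a\|_*$ is its maximum modulus over complex $f_i$, some two of which have $\ell_2$-norm at most $1$, while the others have $\ell_\infty$-norm at most $1$.

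Clearly $\|a\|_\square\le N\|a\|_*$. By Cauchy–Schwarz,
$$\|a\|_*\le\max_v\deg_{|a|}(v).\tag{1}$$

**Lemma 2.** *Suppose that $\sum_e|a_e|f(e_i)g(e_j)\le\eta$ whenever $i\ne j$, the functions $f,g\ge0$ have $\ell_2$-norm at most $1$, and $|\operatorname{supp}f|\le N/T^2$. Then $\|a\|_*\le4^kT^2\|a\|_\square/N+2\eta$.*

*Proof.* Split each of the two $\ell_2$ arguments into its entries of modulus at most $T/\sqrt N$ and the rest. The two bounded parts contribute at most $4^kT^2\|a\|_\square/N$. Each remaining part has support of size at most $N/T^2$. ∎

We treat two settings together.

- In the *matching setting*, every vertex is a *site*, and a *solution* is a perfect matching.
- In the *cycle setting*, the vertices of $V_1$ are paired with those of $V_2$. Each pair is a site, called a *joint*, and every other vertex is a site by itself. An edge $e$ defines an arc from the joint of $e_1$ to the joint of $e_2$. A solution is a perfect matching whose arcs form a single directed cycle.

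Let $v(F)$ be the number of sites met by an edge set $F$. A weighting $h\ge0$ is *$(K,\omega)$-thin* if
$$\sum_{|F|=m,\ v(F)=v}h^F\le\omega K^m(N/m)^{v-(k-1)m}\qquad\text{for all }m,v\ge1.\tag{2}$$
It is a *$(K,\kappa)$-host* if $\|h-\bar w\|_*\le\kappa$ and, for some $1\le\omega\le\log N$, it is $(K,\omega)$-thin with $\omega\max h\le\kappa$.

If $h$ is such a host and $|a|\le B(h+\bar w)$, then Lemma 2 applies to $a$ with $\eta=B(2/T+\kappa)$.

**Theorem 3.** *For all $k\ge3$ and $\tau>0$ there is $\varepsilon>0$ such that for every $K$ there is $\kappa>0$ for which the following holds, in both settings, for large $N$. Let $h$ be a $(K,\kappa)$-host. Suppose that $0\le x\le h/\tau$, that $\deg_x(v)\ge\tau$ for all $v$, and that $\|x-\bar w\|_\square\le\varepsilon N$. Then the support of $x$ contains a solution.*

It is important that $\varepsilon$ does not depend on $K$. The main work is the following special case.

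**Proposition 4.** *For all $k\ge3$ and $B\ge1$ there is $\delta>0$ such that for every $K\ge1$ there is $\kappa>0$ for which the following holds for large $N$. If $h$ is a $(K,\kappa)$-host and $w\le Bh$ is a fractional perfect matching with $\|w-\bar w\|_\square\le\delta N$, then the support of $w$ contains a solution.*

*Proof of Theorem 3 from Proposition 4.* Assume $\tau\le1$. Put $B_0=2(k+1)/\tau$ and $B=(1+B_0)/\tau$, and take $\delta$ from Proposition 4. Choose $\varepsilon\ll1/T\ll\beta\ll\delta,\tau$, and require $\kappa\le1/T$. Define
$$w'_e=\frac{(1-\beta)x_e}{\max\{1,\max_{v\in e}\deg_x(v)\}},\qquad b_v=1-\deg_{w'}(v)\in[\beta,1].$$
Since $\sum_v(\deg_x(v)-1)_+\le k\varepsilon N$, we have $\|x-w'\|_1\le(\beta+2k\varepsilon)N$. The mean $\bar b$ of $b$ is the same on all parts, and $\bar b\le\beta+3k\varepsilon$.

It suffices to find $0\le w''\le B_0x$ with degrees $b$. Indeed, $w=w'+w''$ then has $\|w-x\|_1\le3\beta N$, and Proposition 4 applies. By linear programming duality, we must show for every real vertex function $y$ that
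$$\langle b,y\rangle\le B_0S,\qquad\text{where }S=\sum_ex_e\,y(e)_+,\quad y(e)=\sum_{v\in e}y_v.$$
Adding constants with sum zero to the parts changes neither side. So assume that $y$ has the same mean $t$ on all parts, and that $\|y\|_1=N$.

For a uniformly random edge, Jensen's inequality shows that $\mathbb E|y(e)|$ is at least $k|t|$ and at least $\mathbb E|y_{e_i}+(k-1)t|$. Hence $\mathbb E|y(e)|\ge1/(2k)$. The weighting $\bar w\,(b(e)-(k-1)\bar b)$ has degrees $b$ and lies between $\beta\bar w/2$ and $k\bar w$. With $\bar S=\bar w\sum_ey(e)_+$, this gives
$$\langle b,y\rangle\le(k+1)\bar S-\beta N/(4k).\tag{3}$$

Let $g=y\mathbf 1_{y>T}$, and let $y^-$ be the negative part of $y$. Then
$$y(e)_+\ge g(e)-\sum_{i\ne j}\min\{g_{e_i},y^-_{e_j}\}.$$
If $X\subseteq V_i$ and $Y\subseteq V_j$ with $|X|\le N/T$, the edges meeting both sets have $h$-weight at most $2(|X|+|Y|)/T$. Integrating over the level sets of $g$ and $y^-$ yields
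$$S\ge\tau\|g\|_1-2k^2N/(\tau T).$$

The function $(y-g)(e)_+$ is unchanged if values of $y-g$ below $-kT$ are raised to $-kT$. It is therefore within $1/(8T)$ of a step function with $O_{k,T}(1)$ boxes and values in $[0,kT]$. The cut norm assumption now gives
$$\bar S\le\|g\|_1+S+N/T\le2S/\tau+3k^2N/(\tau^2T).$$
Substituting into (3) proves $\langle b,y\rangle\le B_0S$. ∎

## 3. Proof of Proposition 4

In this section $C$ denotes constants depending only on $k$. Take $L=L(k)$ large compared with all of them, and put
$$\lambda_1=(LBK)^{-100k},\qquad\lambda_2=(LB)^{-100k}.$$
For $\mathbf m=(m_1,m_2)$ write $m=m_1+m_2$ and $\lambda^{\mathbf m}=\lambda_1^{m_1}\lambda_2^{m_2}$. Then
$$(CB)^mK^{m_1}\le(\lambda^{\mathbf m})^{-1/(100k)}.\tag{4}$$

### 3.1 Two scales

For suitable $\delta=\delta(k,B)$ and small $\kappa$, there is a fractional perfect matching $\tilde w\le2B\bar w$ with
$$\|w-\tilde w\|_*\le\lambda_1,\qquad\|\tilde w-\bar w\|_*\le\lambda_2.\tag{5}$$
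By Lemma 2, choosing $\delta$ and $\kappa$ small ensures $\|w-\bar w\|_*\le\lambda_2/2$. By the same lemma, it then suffices to achieve $\|w-\tilde w\|_\square\le\delta'N$ for some $\delta'\ll\lambda_1$.

We use the Frieze–Kannan energy increment. Given partitions of the $V_i$, initially trivial, let $\tilde w$ be the average of $w$ on the product cells. This is a fractional perfect matching. Suppose that $w$ and $\tilde w$ differ by more than $\delta'N$ on some box. Adjust its sides so that each cell is either unsplit or split into two pieces of relative size at least $\delta'/(4k)$. All degrees are $1$, so a difference of $\delta'N/2$ remains.

Refining by this box increases the mean square of $\tilde w/\bar w$ by at least $\delta'^2/4$. For any bounded number of steps the cells have linear size, so $\tilde w\le2B\bar w$ if $\kappa$ is small. The process therefore stops within $16B^2/\delta'^2$ steps, proving (5).

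We may also assume that $\max(w+\tilde w+\bar w)\le\lambda_1^2$.

### 3.2 An exact expansion

Put
$$\pi_e=w_e-\bar w,\qquad a_e=\pi_e(1-\pi_e)^{k-1},\qquad\nu=\bar w(1+\bar w)^{k-1}.$$
All degrees of $\pi$ are zero, and $\nu+a_e=0$ whenever $w_e=0$. It therefore suffices to prove that
$$Z=\sum_{M\text{ a solution}}\ \prod_{e\in M}(\nu+a_e)\ne0.$$

In the cycle setting, call an edge set $\mathcal C$ *closed* if its arcs form vertex-disjoint directed cycles, with loops allowed. Let $c(\mathcal C)$ be the number of these cycles. In the matching setting only the empty set is closed. A matching is *admissible* if it has no nonempty closed subset.

An admissible matching of size $i$ lies in $(N-i)!^{k-1}$ solutions in the matching setting, and in $(N-i-1)!\,(N-i)!^{k-2}$ solutions in the cycle setting. Hence
$$Z=Z_0\sum_{M\text{ admissible}}a^Mf(|M|)+Z_1,\tag{6}$$
where $Z_0\ge e^{-kN}$ is $\nu^N$ times the number of solutions. With falling factorials $(N)_i$, the other terms are as follows.

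- In the matching setting, $f(i)=\nu^{-i}/(N)_i^{k-1}$ and $Z_1=0$.
- In the cycle setting, $f(i)=\nu^{-i}/\big((N-1)_i(N)_i^{k-2}\big)$ for $i<N$, $f(N)=0$, and $Z_1=\sum_{M\text{ a solution}}a^M$.

In the cycle setting, attach a variable $\zeta_\sigma$ to every site. Then $Z_1$ is the coefficient of $\prod_\sigma\zeta_\sigma$ in $N^{-1}\operatorname{tr}Y^N$, where $Y_{\sigma\sigma'}=\zeta_\sigma\sum_{e:\sigma\to\sigma'}a_e\zeta_{e_3}\cdots\zeta_{e_k}$. On the unit torus, (1) and (5) give $\|Y\|\le\|a\|_*\le3\lambda_2$. Therefore
$$|Z_1|\le(3\lambda_2)^N.\tag{7}$$

Let $\beta_l=\sum_i(-1)^i\binom lif(i)$, so that $\beta_0=1$. We claim that
$$|\beta_l|\le(Cl/N)^{l/2}\qquad(1\le l\le N).\tag{8}$$
For $l\ge N/(4k)$ this follows from $0\le f\le e^{kN}$. For smaller $l$, put $N'=N/(1+\bar w)$ and $\Theta=\prod_{s=1}^{k-1}N'/\Gamma_s$. Here the $\Gamma_s$ are independent Gamma variables of shape $N+1$, except that $\Gamma_1$ has shape $N$ in the cycle setting. Then $f(i)=\mathbb E\Theta^i$, so $\beta_l=\mathbb E(1-\Theta)^l$. For $1\le q\le N/4$ we have $\|N'/\Gamma_s\|_q\le2$ and $\|\Gamma_s-N'\|_q\le C\sqrt{qN}$. Telescoping and Hölder's inequality with $q=kl$ give (8).

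Introduce a variable $z_v$ for each vertex, and put $u_v=z_v-1$. Let $\mathcal L$ be the linear functional that is $1$ on square-free monomials in $z$ and $0$ on all other monomials. Then
$$\mathcal L\Big(\prod_vu_v^{d_v}\Big)=\prod_v(-1)^{d_v}(1-d_v).\tag{9}$$
Also $\mathcal L(u^Uz^I)=(-1)^{|U|}\mathbf 1_{U\subseteq I}$. By binomial inversion, the polynomial $\Lambda=\sum_{U\subseteq V_1}\beta_{|U|}u^U$ satisfies $\mathcal L(\Lambda z^{V(M)})=f(|M|)$ for every matching $M$.

Define $g_e=(1-\pi_e)^{1-k}\prod_{v\in e}(1-\pi_ez_v)$ and $\psi_e=g_e+\pi_ez^e$. When $\psi_e$ is expanded in $u$, its linear terms cancel:
$$\psi_e=1+\sum_{I\subseteq e,\ |I|\ge2}\theta_{e,|I|}u^I,\qquad\theta_{e,i}=\pi_e+(1-\pi_e)\Big(\frac{-\pi_e}{1-\pi_e}\Big)^i.$$

Modulo the squares $z_v^2$, we have $g_ea_ez^e\equiv\pi_ez^e$, and so $\psi_e\equiv g_e(1+a_ez^e)$. Since $\pi$ has zero degrees, we also have $\prod_eg_e\equiv g_0$, where $0<g_0=\prod_e(1-\pi_e)^{1-k}\le e^{CN}$. Inclusion–exclusion over the directed cycles of a matching now gives
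$$\Sigma:=g_0\sum_{M\text{ admissible}}a^Mf(|M|)=\mathcal L\Big(\Lambda\sum_{\mathcal C\text{ closed}}(-1)^{c(\mathcal C)}\prod_{e\in\mathcal C}\pi_ez^e\prod_{e\notin\mathcal C}\psi_e\Big).\tag{10}$$

Split the coefficients into two *colours*:
$$\pi^{(1)}=w-\tilde w,\qquad\pi^{(2)}=\tilde w-\bar w,\qquad\theta^{(2)}_{e,i}=\pi^{(2)}_e,\qquad\theta^{(1)}_{e,i}=\theta_{e,i}-\pi^{(2)}_e.$$
Since $|\theta_{e,i}-\pi_e|\le2\pi_e^2$, it follows from (1) and (5) that
$$\|\pi^{(s)}\|_*,\ \|\theta^{(s)}_{\cdot,i}\|_*\le2\lambda_s\qquad(s=1,2).\tag{11}$$

Expand the right side of (10) in $u$ and in the colours. By (9), the surviving terms are indexed by *diagrams* $\mathcal D$. A diagram consists of

- a set $F$ of edges, each coloured $1$ or $2$, and a closed subset $\mathcal C\subseteq F$;
- sets $I_e\subseteq e$ for $e\in F$, with $|I_e|\ge2$ when $e\notin\mathcal C$;
- a set $U\subseteq V_1$ of *leaves*,

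subject to $d_v:=\mathbf 1_U(v)+|\{e:v\in I_e\}|\ne1$ for every $v$. Writing $s(e)$ for the colour of $e$, we have $\Sigma=\sum_{\mathcal D}\beta_{|U|}W(\mathcal D)$, where
$$W(\mathcal D)=(-1)^{c(\mathcal C)}\prod_v(-1)^{d_v}(1-d_v)\prod_{e\in\mathcal C}\pi_e^{(s(e))}\prod_{e\in F\setminus\mathcal C}\theta^{(s(e))}_{e,|I_e|}.$$
The weight $W$ is multiplicative over components, where connectivity is through common sites.

Let $\mathbf m$ count the edges of each colour, and let $l=|U|$. Every leaf lies in an edge, so $l\le\min(m,N)$.

The *degree* of a site is the number of its incidences with edges of $F$, plus the number of leaves in it. A vertex is *essential* if its site has degree at least two. Each $e\in F$ has $c_e\ge2$ essential vertices: they include $e_1,e_2$ if $e\in\mathcal C$, and they include $I_e$ in all cases. Call $e$ *plain* if $c_e=2$. Counting incidences shows that the *excess* of the diagram satisfies
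$$j:=\sum_\sigma(\deg\sigma-2)_++\sum_{e\in F}(c_e-2)=2(k-1)m-2v(F)+l\le2km.\tag{12}$$

A *ring* is a nonempty connected diagram with $j=l=0$. It is *short* if $\lambda^{\mathbf m}>N^{-4}$, and *long* otherwise.

We factor out the short rings. For each site independently, let $\xi_\sigma=2e^{\mathrm i\varphi}$, where $\varphi$ has density $(1+\cos\varphi)/(2\pi)$ on $[0,2\pi]$. Then $\mathbb E\xi_\sigma=1$ and $\mathbb E\xi_\sigma^r=0$ for $r\ge2$. Let $\xi^{\mathcal D}$ be the product over the sites met by $\mathcal D$, and put
$$\Phi(\xi)=\sum_{\mathcal D\text{ a short ring}}W(\mathcal D)\xi^{\mathcal D},\qquad R(\xi)=\sum_{\substack{\mathcal D\text{: no component}\\\text{is a short ring}}}\beta_{|U|}W(\mathcal D)\xi^{\mathcal D}.$$
Taking expectations retains exactly the products of site-disjoint terms. Thus
$$\Sigma=\mathbb E\big[e^{\Phi(\xi)}R(\xi)\big].\tag{13}$$
Let $R_{\mathbf m,j}$ be the part of $R$ with the given parameters. We bound it in two ways, uniformly in $\xi$.

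### 3.3 A bound from sparsity

Coefficients of colour 1 are bounded in modulus by $b^{(1)}=2Bh+3B\bar w$, and those of colour 2 by $b^{(2)}=2B\bar w$. Summing over coloured edge sets with counts $\mathbf m$ that meet $v$ sites, we claim that
$$\sum_F\prod_{e\in F}b_e^{(s(e))}\le\omega(CB)^mK^{m_1}(N/m)^{v-(k-1)m}.\tag{14}$$

Expand the product and take out the constant factors. First choose the $m'\le m_1$ edges weighted by $h$, meeting $v'$ sites. By (2) and $(m/m')^{m'}\le e^m$, they contribute at most $\omega K^{m'}e^m(N/m)^{v'-(k-1)m'}$. The other sites can be chosen in at most $e^{km}(N/m)^{v-v'}$ ways. The other $m''=m-m'$ edges contribute at most
$$\big((2km)^k\bar w\big)^{m''}/m''!\le C^m(m/N)^{(k-1)m''}.$$
Summing over $m'$, $v'$ and the colourings proves (14).

Each coloured edge set supports at most $C^m$ diagrams, and $\prod_v|1-d_v|\le C^m$. Combining (8), (12) and (14) gives
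$$|R_{\mathbf m,j}|\le\omega(CB)^mK^{m_1}(m/N)^{j/2}.\tag{15}$$

### 3.4 A bound from cancellation

We prove that
$$|R_{\mathbf m,j}|\le C^m(\lambda^{\mathbf m})^{1/2}\max\{1,N/m\}^{kj}.\tag{16}$$

Let $J$ be the set of sites that have degree at least three or meet a non-plain edge. Then $|J|\le k\min(j,m)$, so there are at most $C^m\max\{1,N/m\}^{kj}$ choices for $J$. We also regard $J$ as a vertex set.

The *profile* of a diagram records $l$, the set $J^\circ$ of joints in $J$ that lie on cycles of $\mathcal C$, and three numbers for each vertex $v$ in $J$:

- the number $d_v$;
- the number of non-plain edges at $v$;
- the number of plain edges and leaves at $v$.

Given $J$, there are at most $C^m$ profiles. A profile determines $j$ and the essential vertices in $J$. Fix $J$ and a profile that occurs. By (8), it suffices to bound the sum of $W(\mathcal D)\xi^{\mathcal D}$ over the corresponding diagrams in $R_{\mathbf m,j}$ by
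$$C^m(\lambda^{\mathbf m})^{1/2}\max\{1,N/m\}^{l/2}.\tag{17}$$

**Decomposition.** Consider a site of degree two outside $J$. If it is a joint on a cycle of $\mathcal C$, its incidences are the entering and leaving arcs, and $d_v=0$ at both its vertices. Otherwise both incidences are at one vertex $v$, which has $d_v=2$ and contributes a factor $-1$. So the diagram consists of the following pieces, which share no sites outside $J$.

1. Leaves in $J$, and non-plain edges not in $\mathcal C$.
2. Paths of plain edges not in $\mathcal C$, each end being a vertex in $J$ or a leaf outside $J$.
3. Long rings.
4. Segments of cycles of $\mathcal C$ between consecutive joints of $J^\circ$. Each is one non-plain edge or a directed path of plain edges.

**Generating functions.** Mark the three numbers at $v$ by variables $u_v,y_v,y'_v$, in that order. Mark $l,m_1,m_2$ by $t_0,t_1,t_2$. Mark each site outside $J$ by $\zeta_\sigma$, and set $\zeta_\sigma=0$ on $J$. Write $\zeta_v$ for the variable of the site containing $v$.

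Put $\hat\pi=t_1\pi^{(1)}+t_2\pi^{(2)}$ and $\hat\theta=t_1\theta^{(1)}+t_2\theta^{(2)}$. Define a matrix $A$ on vertices, with zero diagonal, and a matrix $A'$ on joints by
$$A_{vv'}=\sum_{e\ni v,v'}\hat\theta_{e,2}\,\zeta^{e\setminus\{v,v'\}},\qquad A'_{\sigma\sigma'}=\sum_{e:\sigma\to\sigma'}\hat\pi_e\,\zeta_{e_3}\cdots\zeta_{e_k}.$$
Let $X=\operatorname{diag}(-\zeta_v)$ and $X'=\operatorname{diag}(\zeta_\sigma)$. Let $r_v=y'_vu_v$ on $J$, let $r_v=-t_0\zeta_v$ on $V_1\setminus J$, and let $r_v=0$ elsewhere.

Let $\mathcal E$ be the set of edges inside $J$ with at least three essential vertices. For $e\in\mathcal E$ put $q_e=y^e\sum_{I\subseteq e,\,|I|\ge2}\hat\theta_{e,|I|}u^I$. The four kinds of pieces are generated by
$$
\begin{aligned}
G_1&=\prod_{v\in V_1\cap J}(1+t_0y'_vu_v)\prod_{e\in\mathcal E}(1+q_e),\\
G_2&=\exp\big(\tfrac12r^{\mathsf T}A(I-XA)^{-1}r\big),\\
G_3&=\exp\Big(\Big[\sum_{i\ge1}\frac{\operatorname{tr}(XA)^i}{2i}-\frac{\operatorname{tr}(X'A')^i}{i}\Big]_{\rm long}\Big),\\
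G_4&=\det(-Q).
\end{aligned}
$$
Here $[\cdot]_{\rm long}$ retains the terms whose exponents $\mathbf m'$ of $(t_1,t_2)$ satisfy $\lambda^{\mathbf m'}\le N^{-4}$. The matrix $Q$ is indexed by $J^\circ$. If $v$ is the vertex of $\sigma$ in $V_1$ and $v'$ is the vertex of $\sigma'$ in $V_2$, then
$$Q_{\sigma\sigma'}=y'_vy'_{v'}(1+u_v)(1+u_{v'})\big[A'(I-X'A')^{-1}\big]_{\sigma\sigma'}+\sum_{e\in\mathcal E,\ e:\sigma\to\sigma'}\frac{\hat\pi_e\,y^e(1+u)^e}{1+q_e}.$$
The determinant supplies one sign $-1$ per directed cycle. Each denominator cancels a factor of $G_1$, which prevents a non-plain edge from being used both in and outside $\mathcal C$.

Every plain edge has $k-2\ge1$ inessential vertices, and these lie outside $J$. Retaining only the monomials square-free in $\zeta$ therefore enforces all remaining disjointness conditions, including that no plain edge is repeated. The factors $1/2$, $1/(2i)$ and $1/i$ remove the choices of direction and starting point.

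The square-free part, evaluated at $\xi$, is obtained by substituting $\zeta_\sigma=\xi_\sigma\xi'_\sigma$ outside $J$ and averaging over an independent copy $\xi'$. Hence the sum to be bounded is
$$\prod_{\sigma\in J}\xi_\sigma\prod_{v\in J}(-1)^{d_v}(1-d_v),$$
which has modulus at most $C^m$, times one Taylor coefficient of $\mathbb E_{\xi'}[G_1G_2G_3G_4]$ in $u,y,y',t$.

**Estimates.** Work on the polydisc
$$|u_v|,|y_v|,|y'_v|\le1,\qquad|\zeta_\sigma|\le4,\qquad|t_0|\le\min\{1,m/N\}^{1/2},\qquad|t_s|\le\lambda_s^{-1/2}\quad(s=1,2).$$
By (11), the colour-$s$ parts of $A$ and $A'$ have operator norm at most $C\lambda_s^{1/2}$. In particular, all the series converge. Since $\|r\|_2^2\le Cm$, we get $|G_2|\le C^m$.

Expand the traces in $G_3$ by colours. A retained colour sequence with counts $\mathbf m'$ contributes at most
$$kNC^{m'}(\lambda^{\mathbf m'})^{1/2}\le kC^{m'}(\lambda^{\mathbf m'})^{1/4}.$$
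These bounds are summable, so $|G_3|\le C$.

The set $\mathcal E$ is a disjoint union of at most $2^k$ boxes with sides in $J$. So (11) gives $|\sum_eq_e|\le Cm$. Both $|q_e|$ and $|\hat\pi_e|$ are at most $C\lambda_1^{-1/2}(w_e+\tilde w_e+\bar w)$. Consequently
$$|q_e|\le\tfrac12,\qquad\sum_{e\in\mathcal E,\ e\ni v}\big(|q_e|^2+|\hat\pi_eq_e|\big)\le C\lambda_1.$$
Using $|1+q|\le\exp(\operatorname{Re}q+|q|^2/2)$, we obtain $|G_1|\le C^m$.

Without its denominators, $Q$ would have norm at most $C\lambda_2^{1/2}$, by (11). By (1), restoring them changes the norm by at most $C\lambda_1$. So $|G_4|\le1$.

Cauchy's coefficient estimate now gives (17), and hence (16).

### 3.5 Nonvanishing

By (16), the nonempty diagrams with $j=0$ or $m>N$ contribute at most $1/4$ to $R$ in modulus. For $j\ge1$ and $m\le N$, take the geometric mean of (15) and (16), with weight $1/(8k)$ on (16). Using (4), we get
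$$|R_{\mathbf m,j}|\le\omega C^m(\lambda^{\mathbf m})^{1/(20k)}(m/N)^{1/4}.$$
These bounds sum to $O(\omega N^{-1/4})$. Therefore
$$|R(\xi)-1|\le\tfrac12\qquad\text{for every }\xi.\tag{18}$$

Next we show that $\Phi$ is concentrated. Changing $\xi_\sigma$ changes $\Phi$ by at most $2c_\sigma$, where $c_\sigma$ is the sum of $|W(\mathcal D)\xi^{\mathcal D}|$ over short rings meeting $\sigma$. Thus $\sum_\sigma c_\sigma^2$ is a sum over pairs of intersecting short rings.

Suppose first that the two rings have different edge sets. The incidence multigraph of their union $F$ is connected and has two distinct cycles, so $v(F)\le(k-1)|F|-1$. Colour shared edges as in the first ring. Then $\lambda^{\mathbf m}>N^{-8}$ and $m\le\log N$, and each coloured $F$ arises from at most $C^m$ pairs. By (4) and (14), these pairs contribute at most $N^{-1/2}$.

For pairs with the same edge set, apply (14) to one ring. Bound each edge coefficient of the other by $CB(\kappa/\omega+\bar w)$. The total is at most
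$$\omega\sum_{m\ge1}\big(CB^2K(\kappa/\omega+\bar w)\big)^m.$$

So $\sum_\sigma c_\sigma^2$ is as small as we wish when $\kappa$ is small and $N$ is large. The bounded-differences inequality, applied to the real and imaginary parts, gives $\mathbb E|e^{\Phi-\mathbb E\Phi}-1|\le1/10$. Also $|\mathbb E\Phi|\le N$, by (4) and (14).

Now (13) and (18) imply
$$|\Sigma|\ge\Big(\frac12-\frac32\cdot\frac1{10}\Big)\big|e^{\mathbb E\Phi}\big|\ge\frac14e^{-N}.$$
By (6), (7) and (10), $|Z|\ge e^{-CN}-(3\lambda_2)^N>0$. This proves Proposition 4. ∎

## 4. The random hypergraph

From now on, $D=pn^{k-1}$ and $\omega=\log\log n$. Implicit constants may depend on all fixed parameters. A subscript restricts the dependence to $k$ and the parameters shown.

Thinness of a weighting of an $n$-vertex $k$-graph means (2) with $n$ in place of $N$. Sites are single vertices unless stated otherwise. Markov's inequality and a union bound over $m$ and $v\le km$ give the following.

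**(M)** If a random weighting satisfies (2) in expectation with parameters $(K,\omega_0)$, then it is $(8kK,\omega_0\omega_1)$-thin with probability at least $1-1/(2\omega_1)$.

Two vertices are *neighbours* if they lie in a common edge. A hypergraph is *linear* if distinct edges share at most one vertex.

**Lemma 5.** *Let $\log n\le D\le\log^2n$. W.h.p. one can delete edges from $\mathrm H_k(n,p)$, at most two at each vertex, to obtain a linear $k$-graph $G$ with the following properties.*

*(G1) All degrees are at most $3D$, and any two vertices have at most $k$ common neighbours.*

*(G2) The weighting $\mathbf 1_G/D$ is $(O_k(1),\omega)$-thin.*

*(G3) As a weighting of ordered $k$-tuples, $\|\mathbf 1_G/D-n^{1-k}\|_*=o(1)$.*

*Proof.* The degree bound is Chernoff's inequality. By a first moment calculation, the incidence graph of any connected set of at most six edges has at most one cycle. So each vertex lies in at most two edges that share two or more vertices with another edge. Delete all such edges. Two vertices then have at most $k-2$ common neighbours in an edge containing both, and at most two others. This gives (G1).

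The expected number of sets of $m$ edges on $v$ vertices is at most
$$\binom nv\binom{v^k}mp^m\le(e^2k^kD)^m(n/m)^{v-(k-1)m}.$$
So (M) gives (G2).

By (1), it suffices to prove (G3) before the deletion. Chernoff's inequality and a union bound give $\|\mathbf 1_G/D-n^{1-k}\|_\square=o(n)$.

Let $P$ be the matrix of pair degrees divided by $D$, with zero diagonal. Fix a small $\zeta>0$. A set of size $y\le\zeta n$ is met at least twice by more than $\sqrt\zeta Dy$ edges with probability at most $(e\sqrt{y/n})^{\sqrt\zeta Dy}$. W.h.p. there is no such set. Hence every set $Y$ of size at most $\zeta n$ can be ordered so that the lower triangle of $P[Y]$ has row sums at most $k^2\sqrt\zeta$. Its column sums are at most $3k$, so $\|P[Y]\|=O_k(\zeta^{1/4})$.

Take $f,g$ as in Lemma 2. The entries of $g$ below $\sqrt{T/n}$ contribute $O_k(T^{-1/2})$, since $\|f\|_1\le\sqrt n/T$. The other entries, together with the support of $f$, occupy at most $2n/T$ vertices. So Lemma 2 applies with $\eta=O_k(T^{-1/4})$ for every large fixed $T$, proving (G3). ∎

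Let $\mu$ be the relevant threshold in Theorem 1. The $k$-graph of all edges meeting a fixed set of fewer than $n/(2k-2)$ vertices contains neither spanning structure. Thus $\mu\ge1/(2k-2)\ge2^{1-k}$.

It suffices to find the spanning structure in every $H\subseteq G$, where $G$ is as in Lemma 5 and $H$ satisfies the following.

**(H1)** $\delta_1(H)\ge2^{-k}D/(k-1)!$.

**(H2)** For all disjoint $X_1,\dots,X_d$, the degrees of the $d$-sets in $X_1\times\dots\times X_d$ sum to at least $(\mu+\gamma)p\binom{n-d}{k-d}\prod_i|X_i|-o(pn^k)$.

Indeed, if $D<\log n$, then w.h.p. there is an isolated vertex and Theorem 1 is vacuous. If $\log n\le D\le\log^2n$, its hypothesis implies (H1) and (H2), even after the deletion in Lemma 5.

If $D>\log^2n$, retain each edge with probability $(\log^2n)/D$. W.h.p. the original hypergraph is such that its sparsification satisfies Lemma 5 with conditional probability at least $1/2$. For each fixed $H$ as in Theorem 1, Chernoff's inequality shows that its sparsification satisfies (H1) and (H2), for the new $p$ and after the deletion, with probability $1-o(1)$. So for each $H$ some sparsification has all these properties.

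## 5. Covering exceptional vertices

**Lemma 6.** *For every $c>0$ there is $\zeta>0$ such that for every $\zeta'>0$ there is $\sigma>0$ for which the following holds for large $n$. Let $G$ be as in Lemma 5, let $H\subseteq G$, and let $W_1,W_2,W_3$ be disjoint vertex sets. Suppose that, for $i=1,2$, every vertex lies in at least $cD$ edges of $H$ whose other vertices are in $W_i$. Let $X$ be a set of at most $\sigma n$ vertices.*

*(a) Some matching of $H[X\cup W_1]$ covers $X$.*

*(b) Suppose also that the following holds.*

> *(C) Whenever $Z_i\subseteq W_i$ with $|Z_1|,|Z_2|\ge\zeta n$ and $|Z_3|\le\zeta'n$, there are loose paths in $H$ with two edges and with three edges from $Z_1$ to $Z_2$, all of whose other vertices are in $W_3\setminus Z_3$.*

*Let $\Pi$ be a nonempty set of $O(1)$ disjoint pairs in $X$. Then $H[X\cup W_1\cup W_2\cup W_3]$ contains $|\Pi|$ disjoint loose paths that cover $X$, have the vertices of the pairs as their ends, and together with the pairs form one cycle. The parity of their total number of edges can be prescribed.*

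*Proof.* Assume $c\le1$. Put $\eta=c^2/100$ and $\zeta=\eta/50$, and assume $\zeta'\le\zeta$. Let $P$ be the adjacency matrix of the neighbour relation of $G$, divided by $D$. Let $Q=P+P^2$, and write $Q(Y,Y')=\mathbf 1_Y^{\mathsf T}Q\mathbf 1_{Y'}$. By (G3), $P$ is within $o(1)$ in operator norm of the constant matrix with entries $1/((k-2)!\,n)$. Hence
$$Q(Y,Y)\le\eta|Y|/2\qquad\text{whenever }|Y|\le8\zeta n.\tag{19}$$

We maintain a set $A$ of *processed* vertices, initially empty, and a family of disjoint paths. In (b), every path has two designated ends, and the initial paths are the pairs in $\Pi$. In (a), the family is initially empty and no ends are designated. A vertex is *free* if it is unprocessed and lies on no path.

**A round.** Start with a set $Y$ of unprocessed *seeds*; in the first round, $Y=X$. While some $v\notin A\cup Y$ has $Q(v,A\cup Y)>\eta$, add it to $Y$.

There will be at most $\zeta'n/(4k)$ seeds over all rounds. By (19), at every moment at most half of $A\cup Y$ consists of non-seeds. Thus $|A\cup Y|\le\zeta'n/(2k)$ throughout.

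By (19) again, we can order $Y$ so that each vertex has $Q$-weight at most $\eta$ to its predecessors. Process $Y$ in this order. Then at all times
$$Q(v,A)\le2\eta\qquad\text{for every unprocessed }v.\tag{20}$$

When processing $x$, act only if $x$ is an end or an uncovered vertex of $X$. In that case choose a uniformly random *available* edge at $x$, as defined below, and call its other vertices *new*. If $x$ is an end, append the edge to its path and make a new vertex the end. Otherwise start a path with this edge, designating two new vertices as its ends in (b).

A vertex becomes *saturated* if, while it is unprocessed, at least $cD/8$ of its neighbours have been chosen as new vertices. An edge of $H$ at $x$ is available if its other vertices are free, lie in $W_1$, and have no saturated neighbour other than $x$. Abort if some vertex has $s_0=\lceil\log\log n\rceil$ saturated vertices within distance two.

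An unprocessed vertex has at most $2\eta D$ processed neighbours, and at most $cD/8+k$ neighbours chosen as new. Any other non-free vertex belongs to a pair of $\Pi$ or to the latest connecting path, constructed below; there are $o(D)$ of these. By linearity:

$(\ast)$ For $i=1,2$, every unprocessed vertex lies in at least $3cD/4$ edges of $H$ whose other vertices are free and in $W_i$.

Before an abort, saturation excludes at most $ks_0$ of these edges, by (G1). So at least $cD/2$ edges are available at each step.

**Connecting.** The first round proves (a), provided it does not abort. For (b), suppose that $j$ paths remain after a round. All their ends are unprocessed. If $j\ge2$, split the paths into two nearly equal groups, and let $Y_1,Y_2$ be their sets of ends. If $j=1$, let $Y_1,Y_2$ consist of one end each.

Run a breadth-first search from $Y_i$ along the edges in $(\ast)$ for $W_i$. Consecutive balls $Y\subseteq Y'$ satisfy
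$$\tfrac34c|Y|\le P(Y,Y')\le|Y||Y'|/n+o\big(\sqrt{|Y||Y'|}\big).$$
So either $|Y'|\ge cn/2$, or the ball grows by a factor tending to infinity. Stop at the first ball of size at least $2\zeta n$. Its last level $Z_i$ has size at least $\zeta n$. Shortest paths from $Y_i$ to $Z_i$ are loose, by linearity, and all have the same length.

At most $\zeta'n$ vertices are non-free, so (C) joins $Z_1$ to $Z_2$ through free vertices of $W_3$. We obtain a connecting path from $Y_1$ to $Y_2$ whose order is both $O_k(\log(n/j))$ and $o(\log n)$.

If $j\ge2$, this merges two paths, and the vertices of the connecting path are the next seeds. If $j=1$, it closes the cycle, and the choice in (C) fixes the parity. For small $\sigma$, the total number of seeds is at most
$$\sigma n+\sum_{j\le\sigma n}O_k(\log(n/j))\le\zeta'n/(4k).$$

**The probability of aborting.** When $x$ is processed, the expected number of new neighbours of $v$ is at most $2DP^2(v,x)/c$. By (20), these conditional expectations sum to at most $cD/25$ while $v$ is unprocessed.

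Fix a set $S$ of $s_0$ vertices, and ignore the at most $ks_0^2$ vertices with two or more neighbours in $S$. Count the other new vertices that have an unprocessed neighbour in $S$ when chosen. The increments are at most $k$, and their conditional expectations sum to at most $s_0cD/25$. If all of $S$ becomes saturated, the count exceeds $s_0cD/9$. This has probability $e^{-\Omega(s_0D)}$.

At most $n\cdot O(D^2)^{s_0}$ sets $S$ lie in a ball of radius two. So w.h.p. the process never aborts. ∎

## 6. Proof of Theorem 1

Let $G$ be as in Lemma 5, and let $H\subseteq G$ satisfy (H1) and (H2). Choose
$$1/r_0\ll\varepsilon\ll\alpha\ll\beta\ll1/s\ll\sigma\ll\zeta'\ll c\ll\rho,\tau\ll\gamma,1/k,$$
and let $\zeta=\zeta(c)$ be given by Lemma 6.

### 6.1 Clusters

We use the sparse regularity lemma [FK, Lemma 4.2]. It states that a $k$-graph whose density between disjoint linear-sized sets is at most $2p$ has an equipartition into a bounded number $r\ge r_0$ of parts with the following property. For all but an $\varepsilon'$-fraction of the $k$-tuples of parts, passing to subsets of relative size at least $\varepsilon'$ changes the density by at most $\varepsilon'p$.

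By (G3), we can apply it to $H$ with $\varepsilon'\ll\varepsilon$. Setting aside fewer than $r$ vertices, we obtain clusters $V_1,\dots,V_r$ of equal size $n_0$. All but $\varepsilon r^k$ of the $k$-sets $f\subseteq[r]$ are *regular*, meaning that for some $q_f\le2$,
$$e_H(X_i:i\in f)=q_fp\prod_{i\in f}|X_i|\pm\varepsilon pn_0^k\qquad\text{for all }X_i\subseteq V_i.\tag{21}$$
An *$f$-edge* is an edge of $H$ with one vertex in each cluster of $f$. Let $R$ be the $k$-graph of regular sets $f$ with $q_f\ge\tau$.

By (G3), each $k$-set of clusters carries at most $(1+o(1))pn_0^k$ edges. Edges with two vertices in one cluster account for an $O_k(1/r)$ fraction of the bound in (H2). So every $d$-set of clusters that lies in at most $\sqrt\varepsilon r^{k-d}$ irregular sets has degree at least $(\mu+\gamma/2)\binom{r-d}{k-d}$ in $R$. There are $O_k(\sqrt\varepsilon r^d)$ other $d$-sets.

Call a set $T$ of $2s$ clusters *Dirac* if $\delta_d(R[T])\ge(\mu+\gamma/4)\binom{2s-d}{k-d}$. By [FK, Lemma 3.4], a random $2s$-set fails to be Dirac with probability at most
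$$\binom{2s}d\big(O_k(\sqrt\varepsilon)+e^{-\Omega_k(\gamma^2s)}\big)\le\sigma^3.$$

We can therefore partition all but fewer than $s$ clusters into blocks of size $s$, so that all but a $\sigma^3$-fraction of the pairs of blocks have Dirac union. Discard each block whose union with more than a quarter of the others is not Dirac. By Dirac's theorem, the remaining blocks can be ordered cyclically with all consecutive unions Dirac.

Let $\mathcal T$ be the family of these unions, and put $\mathcal A=\bigcup\mathcal T$ and $R'=\bigcup_{T\in\mathcal T}R[T]$. Then $|\mathcal A|\ge(1-\sigma/2)r$, and each cluster in $\mathcal A$ lies in exactly two members of $\mathcal T$.

We now define *units*.

- For matchings, a unit $u$ is an edge $f\in R'$. Its vector is $\chi_u=\mathbf 1_f$.
- For cycles, a unit is an edge $f\in R'$ with a pair $\{a,b\}\subset f$. Its vector is $\chi_u=2\mathbf 1_f-\mathbf 1_a-\mathbf 1_b$.

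Every cluster lies in $O_s(1)$ units.

**Claim 7.** *Let $(n_i)_{i\in\mathcal A}$ be integers in $[(1-5\rho)n_0,(1+\rho)n_0]$. Suppose their sum is divisible by $k$ for matchings, or by $2k-2$ for cycles. Then $(n_i)=\sum_uN_u\chi_u$ for some integers $N_u\ge\beta n_0$.*

*Proof.* Choose $s'$ divisible by $k(k-1)$ with $20\rho\le1-s'/(2s)\le21\rho$. Every $s'$-subset $T'$ of a Dirac set $T$ has $\delta_d(R[T'])\ge(\mu+\gamma/8)\binom{s'-d}{k-d}$. It therefore has a perfect matching, respectively a loose Hamilton cycle. So $\mathbf 1_{T'}$ lies in the cone generated by the $\chi_u$.

The convex hull of these indicators is $\{x\in[0,1]^T:\sum_ix_i=s'\}$. Hence the cone contains every nonnegative vector on $T$ whose maximum is at most $2s/s'$ times its mean. Subtract $2\beta n_0\sum_u\chi_u$ from $(n_i)$, and divide each remaining coordinate equally between its two members of $\mathcal T$. This gives a real solution with all coefficients at least $2\beta n_0$.

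The lattice generated by the $\chi_u$ contains $\mathbf 1_i-\mathbf 1_j$ for all $i,j\in T\in\mathcal T$. For matchings, subtract two of the vectors $\mathbf 1_{T'}$. For cycles, subtract the vectors of two units on the same edge, and use that $R[T]$ is connected. Consecutive members of $\mathcal T$ overlap, so the lattice contains every integer vector satisfying the divisibility condition. Round the real solution down, and correct the error with coefficients $O(1)$. ∎

### 6.2 Cleaning and reserving vertices

Put $D_0=pn_0^{k-1}$. Delete all vertices lying in more than $3D_0$ $f$-edges for some $f\in R'$. By (21), there are at most $\varepsilon n_0$ of these for each pair $(f,i)$ with $i\in f$.

Next, repeatedly delete any vertex of a cluster $V_i$ that lies in fewer than $\tau D_0/2$ remaining $f$-edges for some $f\in R'$ containing $i$. Charge it to $(f,i)$. No pair receives $\sqrt\varepsilon n_0$ charges. At the first such moment each cluster would have lost only $O_s(\sqrt\varepsilon n_0)$ vertices, and the charged set would violate (21).

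Let $V'_i$ be what remains of $V_i$, and let $X$ be the complement of $\bigcup_{i\in\mathcal A}V'_i$. Then $|X|\le3\sigma n/4$.

Independently give every vertex at most one label. Put it in each of $W_1,W_2,W_3$ with probability $\rho$, and in $W_0$ with probability $1/2$. For each unit $u$ containing $i$, put a vertex of $V'_i$ in the *reserved set* $W_{u,i}$ with probability $\alpha$. Write $W_u=\bigcup_iW_{u,i}$. Some outcome has the following properties.

**(L1)** The degree assumption of Lemma 6 holds.

**(L2)** We have $|W_j\cap V_i|=(1\pm0.1)\rho n_0$ for $j=1,2,3$, and $\alpha n_0/2\le|W_{u,i}|\le2\alpha n_0$.

**(L3)** Let $u$ be a unit on $f$, let $i\in f$, and let $v\in V'_i$. Among the $f$-edges at $v$:

- at least $\tau\alpha^{k-1}D_0/4$ have all other vertices in $W_u$;
- at least $\tau2^{-k-1}D_0$ have all other vertices in $W_0\setminus X$;
- at most $4k\alpha D_0$ have some other vertex in $W_u$.

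To see this, divide each $V_i$ and each $V'_i$ into groups of $\Theta(D)$ vertices, and impose the proportions needed for (L2) on each group. By linearity and Chernoff's inequality, each individual requirement fails with probability $e^{-\Omega(D)}$. It shares variables with $O(D^2)$ others. So the Lovász local lemma applies.

We next verify (C). Given $Z_1,Z_2,Z_3$, call a cluster *bad* if it contains more than $\rho n_0/2$ vertices of $Z_3$. There are at most $3\zeta'r/\rho$ bad clusters. All but $O_\gamma(\sqrt\varepsilon r)$ clusters have degree at least $(\mu+\gamma/3)\binom{r-1}{k-1}$ in $R$. Choose two such clusters $a,b$ with $|Z_1\cap V_a|,|Z_2\cap V_b|\ge\zeta n_0/2$.

Since $\mu\ge2^{1-k}$, the edges of $R$ at $a$ with no other bad cluster cover more than $r/2$ clusters besides $a$. The same holds for $b$. So there are such edges $f\ni a$ and $f'\ni b$ sharing a cluster $i\ne a,b$. Choose $j\in f\setminus\{a,i\}$, and consider the walks
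$$a,f,i,f',b\qquad\text{and}\qquad a,f,j,f,i,f',b.$$
For either walk, assign disjoint sets of size $\Omega_k(\zeta n_0)$ to the vertex positions of the corresponding loose path, each inside the prescribed cluster. Use subsets of $Z_1,Z_2$ at the ends, and subsets of $W_3\setminus Z_3$ elsewhere. Working backwards along the path, (21) shows that most vertices in each linking set can be continued to the end. This proves (C).

Finally, we record how Theorem 3 will be applied. Let $u$ be a unit on $f$, and let $W_{u,i}\subseteq U_i\subseteq V'_i$ for $i\in f$, where all $U_i$ have the same size $N\ge\beta n_0$. On $\prod_iU_i$ put
$$h=\frac{\mathbf 1_G}{pN^{k-1}},\qquad x=\frac{\mathbf 1_H}{q_fpN^{k-1}}.$$
Then $x\le h/\tau$. By (L3) and (21), all degrees of $x$ are at least $\tau\alpha^{k-1}/8$, and $\|x-\bar w\|_\square\le\varepsilon N/(\tau\beta^k)$. Moreover $\|h-\bar w\|_*=o(1)$ by (G3), and $\omega\max h=o(1)$. Theorem 3 therefore gives:

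$(\dagger)$ In either setting, if $h$ is $(O(1),\omega)$-thin, then $H$ contains a solution on $\prod_iU_i$.

### 6.3 Perfect matchings

Cover $X$ by Lemma 6(a). The uncovered parts of the clusters in $\mathcal A$ contain all the reserved sets, and their sizes satisfy Claim 7. Partition them into sets $U_{u,i}\supseteq W_{u,i}$ of size $N_u$. By (G2) and $(\dagger)$, each unit has a perfect matching on its sets. This proves Theorem 1(a).

### 6.4 Loose Hamilton cycles

**Linking the units.** For each unit $u=(f,\{a,b\})$, choose $y_u\in W_{u,a}$ and $z_u\in W_{u,b}$ independently and uniformly. Let $\Pi$ be the set of pairs $\{y_u,z_u\}$, and regard each pair as one site.

A fixed set of $m$ edges covers at least $t$ of these pairs with probability $O((m/n)^t)$, where $t\le|\Pi|=O(1)$. This compensates in (2) for the loss of $t$ sites. By (G2) and (M), we can fix $\Pi$ so that $\mathbf 1_G/D$ is $(O(1),\omega)$-thin for the new sites.

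Apply Lemma 6(b) to $\Pi$ and $X\cup\bigcup\Pi$. Let $\mathcal P$ be the resulting family of paths, with $\ell$ edges in total. For $i\in\mathcal A$, let $n_i$ be the number of vertices of $V_i$ not on $\mathcal P$, plus the number of units containing $i$. Then
$$\sum_in_i=n-(k-1)\ell-|\Pi|+k|\Pi|.$$
Choose the parity of $\ell$ so that this is divisible by $2k-2$, and take the integers $N_u$ from Claim 7.

**Choosing every second edge.** We construct disjoint random matchings $M_u$ avoiding $\mathcal P$. For $u=(f,\{a,b\})$, the matching $M_u$ will consist of $N_u-1$ $f$-edges. It will cover $(W_{u,a}\cup W_{u,b})\setminus\{y_u,z_u\}$ and no other reserved vertex. The union $M$ of these matchings will satisfy
$$\mathbb P(F\subseteq M)\le(O(1)/D)^{|F|}\qquad\text{for every edge set }F.\tag{22}$$

Give each reserved vertex that must be covered a list of $L_0=\lceil\tau2^{-k-1}D_0\rceil$ edges of the required type, with their other vertices in $W_0\setminus X$. Choose one edge from each list independently and uniformly. A bad event is the choice of two given intersecting edges, and has probability $L_0^{-2}$. By (L3), each list is involved in at most $L_0\cdot O_s(\alpha D_0)\le L_0^2/100$ bad events.

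The local lemma applies with weights $2L_0^{-2}$. Conditioning on the absence of bad events multiplies the probability of any event by at most $(1-2L_0^{-2})^{-t}$, where $t$ is the number of bad events sharing a variable with it [HSS]. So, under this conditioning, any $m$ given edges are chosen with probability at most $(2/L_0)^m$.

Complete the $M_u$ one edge at a time. At each step choose uniformly among the edges of the required type on unused, unreserved vertices. Every cluster in $\mathcal A$ lies in $f\setminus\{a,b\}$ for some unit, so it always has at least $\beta n_0-O_s(\alpha n_0)\ge\beta n_0/2$ such vertices. By (21), each of the at most $n$ steps has $\Omega(nD)$ choices. This proves (22).

By (22) and (M), we can fix $M$ so that $g=\mathbf 1_G/D+\mathbf 1_M$ is $(O(1),\omega)$-thin, still with the pairs of $\Pi$ as sites.

**Completing the cycle.** For $u=(f,\{a,b\})$, put
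$$U_{u,a}=(V(M_u)\cap V_a)\cup\{y_u\},\qquad U_{u,b}=(V(M_u)\cap V_b)\cup\{z_u\}.$$
By the choice of the $N_u$, the vertices outside $\mathcal P$ and $M$ can be partitioned into sets $U_{u,i}$ of size $N_u$, for $i\in f\setminus\{a,b\}$, with $W_{u,i}\subseteq U_{u,i}\subseteq V'_i$. Use the cycle setting on $\prod_{i\in f}U_{u,i}$. Its joints are $\{y_u,z_u\}$ and the pairs $e\cap(V_a\cup V_b)$ for $e\in M_u$.

We check thinness in this setting. Let $F$ consist of $m$ edges of $G$ in this product, meeting $v$ sites. Add to $F$ the $t\le m$ edges of $M_u$ whose joints are entirely covered by $F$. The resulting set $F^+$ determines $F$ and satisfies $g^{F^+}\ge D^{-m}$. It has $m+t$ edges and meets $v+(k-1)t$ of the sites used for $g$. The exponent in (2) is thus unchanged, and
$$\sum_FD^{-m}\le\sum_{t\le m}\omega\,O(1)^{m+t}\Big(\frac n{m+t}\Big)^{v-(k-1)m}\le\omega\,O(1)^m(N_u/m)^{v-(k-1)m}.$$

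So $(\dagger)$ gives a solution $M'_u$. The union $M_u\cup M'_u$ is a single loose path from $y_u$ to $z_u$, and it covers $V(M_u)$ and all the sets $U_{u,i}$. Replace each pair $\{y_u,z_u\}$ in the cycle formed by $\mathcal P$ and $\Pi$ with this path. The result is a loose Hamilton cycle of $H$, proving Theorem 1(b). ∎

## References

- [AKLMS] J. D. Alvarado, Y. Kohayakawa, R. Lang, G. O. Mota, H. Stagni, *Resilience for loose Hamilton cycles*, arXiv:2309.14197.
- [CC] M. Chertkov, V. Chernyak, *Loop series for discrete statistical models on graphs*, J. Stat. Mech. (2006), P06009.
- [DFLS] A. Dudek, A. Frieze, P.-S. Loh, S. Speiss, *Optimal divisibility conditions for loose Hamilton cycles in random hypergraphs*, Electron. J. Combin. 19 (2012).
- [EMM] S. Eberhard, F. Manners, R. Mrazović, *Transversals in quasirandom Latin squares*, Proc. London Math. Soc. (2023).
- [FH] A. Ferber, L. Hirschfeld, *Co-degrees resilience for perfect matchings in random hypergraphs*, Electron. J. Combin. 27 (2020).
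- [FK] A. Ferber, M. Kwan, *Dirac-type theorems in random hypergraphs*, arXiv:2006.04370.
- [Go] C. D. Godsil, *Hermite polynomials and a duality relation for matchings polynomials*, Combinatorica 1 (1981).
- [HLWY] J. Han, H. Lu, B. Wang, F. Yuan, *Exact minimum $d$-degree thresholds for hypergraph perfect matchings*, arXiv:2608.21347.
- [HSS] B. Haeupler, B. Saha, A. Srinivasan, *New constructive aspects of the Lovász local lemma*, J. ACM 58 (2011).
- [JKV] A. Johansson, J. Kahn, V. Vu, *Factors in random graphs*, Random Structures Algorithms 33 (2008).
- [JLS] F. Joos, R. Lang, N. Sanhueza-Matamala, *Robust Hamiltonicity*, arXiv:2312.15262.
- [KKKOP] D. Y. Kang, T. Kelly, D. Kühn, D. Osthus, V. Pfenninger, *Perfect matchings in random sparsifications of Dirac hypergraphs*, arXiv:2211.01325.
- [KMP] T. Kelly, A. Müyesser, A. Pokrovskiy, *Optimal spread for spanning subgraphs of Dirac hypergraphs*, J. Combin. Theory Ser. B 169 (2024).
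- [LS] C. Lee, B. Sudakov, *Dirac's theorem for random graphs*, Random Structures Algorithms 41 (2012).
- [OOS] J. Ortega-Cerdà, M. Ounaïes, K. Seip, *The Sidon constant for homogeneous polynomials*, preprint (2009).
- [PSSS] H. T. Pham, A. Sah, M. Sawhney, M. Simkin, *A toolkit for robust thresholds*, arXiv:2210.03064.
- [PT] K. Petrova, M. Trujić, *Transference for loose Hamilton cycles in random 3-uniform hypergraphs*, arXiv:2205.11421.
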